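\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}
\newtheorem{thme}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\rmq}{\noindent\textbf{Remark:} }
\newcommand{\Gs}{G^{\mathrm{sc}}}
\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\kc}{\mathfrak{c}}
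\newcommand{\kD}{\mathfrak{D}}
\newcommand{\Est}{E_{\mathrm{st}}}

\begin{document}
\title{Topological mirror symmetry for multiplicative Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{center}\textbf{Abstract:}\end{center}
We prove an analogue of the Hausel--Thaddeus conjecture for group-valued Higgs bundles on an elliptic curve. Under explicit numerical conditions on the poles, mirror moduli spaces have the same stringy $E$-function. The result covers every almost simple group, the mirror being a twisted system when the group is not simply laced. It holds over the whole Hitchin base and in all degrees. The main step is to show that the normalized moduli spaces have trivial canonical sheaf and canonical singularities, including at strictly semistable points.

\begin{center}\textbf{R\'esum\'e:}\end{center}
Nous d\'emontrons un analogue de la conjecture de Hausel--Thaddeus pour les fibr\'es de Higgs multiplicatifs sur une courbe elliptique, pour tout groupe presque simple et sous des conditions num\'eriques explicites sur les p\^oles. L'\'etape principale consiste \`a montrer que les espaces de modules normalis\'es ont un faisceau canonique trivial et des singularit\'es canoniques.

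\section*{Introduction}

We work over $\bC$. Let $C$ be a smooth projective curve and $G$ an almost simple group, with simply connected cover $\Gs$ and Langlands dual $G^\vee$. The Hitchin fibrations of $G$ and $G^\vee$ have the same base and dual generic fibres \cite{HT,DP}. Hausel and Thaddeus predicted that this duality is visible on the Hodge numbers of the total spaces, singular fibres included. For $SL_n$ and degrees prime to $n$, their formula reads
\[
\Est^{B}(M_{SL_n})=\Est^{B}(M_{PGL_n}),
\]
where $\Est^B$ is the stringy $E$-polynomial twisted by a suitable gerbe. It was proved by Groechenig, Wyss and Ziegler \cite{GWZ}, and again by Maulik and Shen \cite{MS}.

Our subject is the version in which the Higgs field takes values in the group. A \emph{multiplicative Higgs bundle} is a $G$-bundle $E$ with a meromorphic section $\varphi$ of $E\times^G\Gs$, whose poles at fixed points $x_i$ are bounded by dominant coweights $\lambda_i$. The fundamental characters of $\varphi$ define a projective morphism
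\[
h:M\to A
\]
from the moduli space of semistable pairs to an affine space. When $C$ is an elliptic curve, this is the integrable system of Hurtubise and Markman \cite{HM}. It is related to singular monopoles on $C\times S^1$ \cite{CH}. On arbitrary curves it was used by Frenkel and Ng\^o \cite{FN} and by Wang \cite{Wa} to study the trace formula.

Elliott and Pestun \cite{EP} conjectured that these systems come in mirror pairs. Gallego \cite{Ga} identified the pairs and proved that their generic fibres are dual. One has to let $G$ act by conjugation twisted by a diagram automorphism $\theta$. For $G$ simply laced, the mirror of $(G,\theta)$ is the untwisted system of a group $G'$, which is $G^\vee$ when $\theta=1$:
\[
\begin{array}{c|ccccc}
(G,\theta)&A_l,\ D_l,\ E_l&{}^2A_{2l-1}&{}^2D_{l+1}&{}^2E_6&{}^3D_4\\ \hline
G'&A_l,\ D_l,\ E_l&B_l&C_l&F_4&G_2
\end{array}
\]
Every almost simple group occurs as a $G'$. The question of a multiplicative Hausel--Thaddeus formula is left aside in the introduction of \cite{Ga}, and to our knowledge it has remained open.

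We call \emph{Hitchin variety} the normalization of an irreducible component of $M$ which dominates $A$. It is projective over all of $A$. The poles will be assumed \emph{ample} in the sense of Definition \ref{ample}. This holds, for instance, if $\sum_i\langle\alpha,\lambda_i\rangle\geq 6$ for every simple root $\alpha$. We write $\Est$ for Batyrev's stringy $E$-function \cite{Ba1}.

\begin{thme}\label{A}
Let $C$ be an elliptic curve. Let $X$ and $X'$ be Hitchin varieties of two mirror systems with ample pole data, of arbitrary degrees. Then
\[
\Est(X;u,v)=\Est(X';u,v).
\]
The same equality holds above every constructible subset of $A$, in particular fibre by fibre.
\end{thme}

No gerbe and no coprimality condition appear. For $SL_n$ with suitable minuscule poles, $X$ is smooth and the theorem is an equality between ordinary and orbifold $E$-polynomials (Corollary \ref{smooth}).

We use the $p$-adic method of \cite{GWZ}. There it is applied to orbifolds, whereas our spaces have two further kinds of singularities: those of affine Schubert varieties, and those of strictly semistable points. It is therefore not clear in advance that $\Est(X)$ is even defined. This is settled by the following result.

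\begin{thme}\label{B}
For an ample pole datum on an elliptic curve, every Hitchin variety has trivial canonical sheaf and canonical singularities.
\end{thme}

One also needs to control the generic fibre over the field $\bC(A)$ itself, and not only over its algebraic closure.

\begin{thme}\label{C}
For an ample pole datum on an elliptic curve, there is a Hitchin variety of each degree $d\in\pi_1(G)$. Their generic fibres are all isomorphic to one abelian variety $P$ over $\bC(A)$. For two mirror systems with ample data, $P'$ is the dual of $P$.
\end{thme}

The duality in Theorem \ref{C} is due to Gallego, who derives it from \cite{DP}. We include a proof under our numerical hypotheses. The new point is that every component has a rational section, which explains the absence of gerbes. We start from Steinberg's section, extended to the Vinberg monoid as in \cite{Bo}, and move it to the other components by modifications at the poles.

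The first section contains the group theory: the twisted adjoint quotient of the Vinberg monoid, its section, and its behaviour along the boundary.

The second section introduces the moduli spaces and studies their singularities. We show that the points with infinite automorphism group have codimension at least four, and that the Hurtubise--Markman form extends across them on a resolution.

The third section describes the generic fibre and completes the proofs of Theorems \ref{B} and \ref{C}.

The fourth section compares volumes over local fields and deduces Theorem \ref{A}.

\section{The Vinberg monoid and its twisted adjoint quotient}

\subsection{Notation and reminders}\label{reminders}
Let $\Gs$ be a pinned, simply connected, almost simple group, with maximal torus $T$ and opposite maximal unipotent subgroups $U,U^-$. We write $\alpha_j$ and $\omega_j$ ($j\in I$) for the simple roots and fundamental weights, and $V_\mu$ for the irreducible representations. Let $\theta$ be a pinned automorphism, assumed trivial in type $A_{2l}$, and let $\bar I$ be the set of $\theta$-orbits in $I$.

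Put $Z=Z(\Gs)^\theta$. A \emph{type} is a pair $(G,\theta)$ with $G=\Gs/Z_0$ and $Z_0\subset Z$. We set
\[
\bar G=\Gs/Z,\qquad H=(\Gs)^\theta/Z_0,\qquad S=T^\theta/Z_0,\qquad \Lambda=X_*(S).
\]
The group $(\Gs)^\theta$ is simply connected and almost simple with centre $Z$, so that $\pi_1(H_{\rm ad})=\pi_1(\bar G)$. Its fundamental weights are the restrictions of the $\omega_j$ and are indexed by $\bar I$. We write $\varpi_o^\vee$ ($o\in\bar I$) for its fundamental coweights and $W$ for its Weyl group. The normalizer of $S$ in $G$ acts on $S$ through $W$.

For a root $\alpha$, let $N\alpha$ be the sum of the roots in its $\theta$-orbit. The $N\alpha$ are the roots of a simply connected group $G_\theta$, with maximal torus $T_\theta=T/(1-\theta)T$, Weyl group $W$ and fundamental weights $\omega_o=\sum_{j\in o}\omega_j$. If $\Gs$ is simply laced, the root system of $G_\theta$ is dual to that of $H$.

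\begin{defi}
For $G$ simply laced, the mirror of $(G,\theta)$ is the type $(G',1)$, where $G'=H^\vee$ is regarded as a quotient of $G_\theta$.
\end{defi}

Objects attached to the mirror carry a prime. Thus $T'=T_\theta$, $W'=W$, and $\Lambda'$ is the dual of $\Lambda$.

Let $G_+=(T\times\Gs)/Z(\Gs)$, the centre being embedded antidiagonally. The Vinberg monoid $V$ is the closure of $G_+$ in $\bA^I\times\prod_j\End(V_{\omega_j})$ under
\[
(z,g)\mapsto\big(\alpha_j(z),\ \omega_j(z)\,g\big)_{j\in I}.
\]
We denote the coordinates of $v\in V$ by $b_j(v)$ and $v_j$. The map $(\alpha_j(z))_j\mapsto(z,z^{-1})$ extends to a morphism $\bA^I\to V$, $b\mapsto\psi_b$. The element $e=\psi_0$ acts in each $V_{\omega_j}$ as the projector onto the highest weight line. We use the following results of Vinberg \cite{Vi}.
\begin{enumerate}
\item[(V1)] $\bC[V]=\bigoplus z^\nu\otimes\End(V_\mu)^*$, summed over $\mu$ dominant and $\nu\geq\mu$.
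\item[(V2)] The map $U^-\times T\times\bA^I\times U\to V$, $(u^-,t,b,u)\mapsto u^-t\psi_bu$, is an open immersion. Here $T\subset\Gs$.
\item[(V3)] The $v$ with $b(v)=0$ and all $v_j\neq0$ form the set $\Gs e\,\Gs$.
\end{enumerate}
The group $G$ acts on $V$ by $g\cdot v=gv\theta(g)^{-1}$. This commutes with the action of $T$ by the central elements $(z,1)$, which we write $v\mapsto zv$.

\subsection{The twisted Steinberg map and its section}
For $\theta=1$, the results of this subsection are due to Bouthier \cite{Bo}, who extended those of Steinberg \cite{S1}. Twisted versions appear in \cite{Mo,XZ,Ga}. We give the proofs because we need the exact equivariance of the section.

If $\theta\mu=\mu$, let $\theta_\mu$ be the operator on $V_\mu$ which induces $\theta$ and fixes the highest weight vectors. For $o\in\bar I$, the monoid $V$ acts on $V_{\omega_o}\subset\bigotimes_{j\in o}V_{\omega_j}$, and we put $\chi_o(v)=\Tr(v\theta_{\omega_o})$. Let $\kc=\bA^I\times\bA^{\bar I}$, on which $T$ acts with weights $\alpha_j$ and $\omega_o$, and let
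\[
\chi=(b_j,\chi_o):V\to\kc .
\]
If $\Delta_j(g)$ is the diagonal coefficient of $g\in\Gs$ at the highest weight line of $V_{\omega_j}$, then
\begin{equation}\label{boundary}
\chi_o(ge)=\prod_{j\in o}\Delta_j(g).
\end{equation}

\begin{prop}\label{quot}
The map $\chi$ identifies $\kc$ with $V/\!/G$.
\end{prop}
\begin{proof}
By Schur's lemma, the invariants in $\End(V_\mu)^*$ are spanned by $\Tr(\,\cdot\,\theta_\mu)$ if $\theta\mu=\mu$, and vanish otherwise. With (V1), this gives a basis of $\bC[V]^G$ indexed by the pairs $\mu=\sum n_o\omega_o$, $\nu=\mu+\sum k_j\alpha_j$, with $n_o,k_j\geq 0$. The monomial $\prod b_j^{k_j}\prod\chi_o^{n_o}$ is the basis element of index $(\mu,\nu)$ plus a combination of elements of index $(\mu_1,\nu)$ with $\mu_1<\mu$. So the monomials also form a basis.
\end{proof}

\begin{prop}\label{section}
There are a homomorphism $\tau:T\to\bar G$ and a section $\sigma$ of $\chi$ such that $\sigma(zc)=\tau(z)^{-1}\cdot z\sigma(c)$ for all $z\in T$ and $c\in\kc$.
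\end{prop}
\begin{proof}
Choose an index $j(o)$ in each orbit $o$, and an order on $\bar I$. Let $g_j(y)$ be the image of $\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$ in the subgroup $SL_2$ attached to $\alpha_j$. Put
\[
g(a)=\prod_o g_{j(o)}(a_o),\qquad \epsilon(b,a)=g(a)\psi_b .
\]
The factor $g_j$ shifts weights by multiples of $\alpha_j$, and the simple roots are independent. Hence $\Delta_j(g(a))$ equals $a_o$ if $j=j(o)$, and equals $1$ if $j$ is not a chosen index. By \eqref{boundary}, $\chi\epsilon(0,a)=(0,a)$.

Let $w=\prod s_{j(o)}$. We can write $g(a)=\prod x_{\beta_o}(\pm a_o)\,\dot w$, where the root $\beta_o$ is $\alpha_{j(o)}$ plus a combination of the preceding $\alpha_{j(o_1)}$. For $t\in T$, put $z=w^{-1}(t)\theta(t)^{-1}$. Since $(1,z)=(z,1)\psi_{\alpha(z)^{-1}}$, we have
\[
t\cdot\epsilon(b,a)=z\,\epsilon\big(\alpha_j(z)^{-1}b_j,\ \beta_o(t)a_o\big).
\]
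Applying $\chi$ at $b=0$ gives $\beta_o(t)=\omega_o(z)^{-1}$. Therefore $t\cdot\epsilon(c)=z\,\epsilon(z^{-1}c)$.

If $z=1$, then all $\beta_o(t)$, and hence all $\alpha_{j(o)}(t)$, equal $1$. So $w$ fixes $t$, then $\theta$ fixes $t$, and finally $t\in Z$. Conversely, $z=1$ for $t\in Z$. Thus $t\mapsto z$ induces an isomorphism $T/Z\to T$, and we let $\tau$ be its inverse.

The endomorphism $\chi\epsilon$ of $\kc$ is $T$-equivariant. It preserves $b$ and is the identity on $\{b=0\}$, so its differential at the origin is invertible. The cocharacter $2\rho^\vee$ has positive weights on $\kc$, so $\chi\epsilon$ is an automorphism by the graded Nakayama lemma. We take $\sigma=\epsilon\circ(\chi\epsilon)^{-1}$.
\end{proof}

\subsection{The quotient over the group of units}\label{units}
The fibre of $V$ over $b=(1,\dots,1)$ is $\Gs$. We recall the structure of its quotient \cite{S2,Mo,KLP}. The closed orbits are those which meet $T$, and $\Gs/\!/G=T_\theta/W$. By Jantzen's formula, $\chi_o|_T$ is the fundamental character of $G_\theta$ of weight $\omega_o$. The stabilizer $L\subset G$ of $t\in T$ is connected and reductive, with maximal torus $S$. Its roots are the $\alpha|_S$ such that $N\alpha(t)=1$, and their coroots are the same as in $H$. The normal space to the orbit at $t$ is the adjoint representation $\mathfrak l$ of $L$.

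By Luna's slice theorem, $[\Gs/G]\to T_\theta/W$ is therefore isomorphic to $[\mathfrak l/L]\to\mathfrak l/\!/L$, \'etale locally near the image of $t$. Let $\kD\subset T_\theta/W$ be the image of the kernels of the $N\alpha$. Outside $\kD$ we have $L=S$. On a dense open subset $\kD^\sharp\subset\kD$, the group $L$ has semisimple rank one.

\subsection{The regular semisimple locus at the boundary}
Let $\kc^{rs}\subset\kc$ be the largest open subset over which $\chi$ is an \'etale locally trivial bundle with fibre $G/S$. It is stable under $T$. Over $\kc^{rs}$, the stack $[V/G]$ is a gerbe banded by a torus $J$. On $(T_\theta/W)\smallsetminus\kD$, this torus is the twist of $S$ by the $W$-cover coming from $T_\theta$.

\begin{prop}\label{rs}
\begin{enumerate}
\item The open set $\kc^{rs}$ contains $\chi(e)=(0,1)$ and meets every fibre of $\kc\to\bA^I$.
\item For $j\in o$, let $D_j=\{(b,a)\in\kc^{rs}\mid b_j=0,\ a_o\neq0\}$. If $G=\bar G$, the cocharacter $\varpi_o^\vee$ of $J_{\chi(e)}=S$ extends to a cocharacter of $J|_{D_j}$.
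\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that $\chi(v)=(0,1)$. Then all the $v_j$ are nonzero. By (V3), we may assume after twisted conjugation that $v=ge$. By \eqref{boundary}, all the $\Delta_j(g)$ are nonzero, so $g\in U^-tU$ with $t\in T$. Since $Ue=e=eU^-$, the element $v$ is in the orbit of $te$. Finally $\omega_o(t)=1$ for all $o$, which means that $t\in(1-\theta)T$. So the fibre is the orbit of $e$, and this orbit is closed.

If $ge=e\theta(g)$, then $g\in TU$ and $\theta(g)\in TU^-$. Hence $g\in T$, and then $g=\theta(g)$. The stabilizer of $e$ is thus $S$. By (V2), $V$ is smooth at $e$, and its tangent space is spanned by those of the orbit and of the subvariety $\{t\psi_b\}$. The torus $S$ fixes this subvariety pointwise, so it acts trivially on the normal space. Luna's theorem gives $\chi(e)\in\kc^{rs}$.

For any $b$, the point $(s^2b,1)$ lies in $\kc^{rs}$ when $s\neq 0$ is small. Its translate by $(2\rho^\vee)(s)^{-1}$ lies above $b$.

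(2) The highest weights of $\bigwedge^2V_{\omega_j}$ are at most $2\omega_j-\alpha_j$. By (V1), the coefficients of $\bigwedge^2v_j$ are therefore divisible by $b_j$. So above $D_j$ the endomorphism $v_j$ has rank at most one, and it is nonzero because $\chi_o(v)\neq0$. The stabilizer of $v$ in $\Gs$ acts on the line $\operatorname{im}v_j$, compatibly with conjugation. This defines a global section of the local system $X^*(J)\otimes\mathbb Q$ on $D_j$, whose value at $\chi(e)$ is the restriction of $\omega_j$. The monodromy acts through $W$, and this fundamental weight has the same stabilizer in $W$ as $\varpi_o^\vee$. Since $D_j$ is connected, the assertion follows.
\end{proof}

\section{The moduli space and its singularities}

\subsection{Multiplicative Higgs bundles}\label{moduli}
From now on $C$ is an elliptic curve, with a nonzero regular $1$-form $dx$. A \emph{pole datum} is a $T$-torsor $\cL$ on $C$ together with nonzero sections $b_j$ of the line bundles $\alpha_j(\cL)$. Let $x_i$ be the points where some $b_j$ vanishes, and $C^\circ$ their complement. We define dominant coweights $\lambda_i$ of $\Gad$ by $\langle\alpha_j,\lambda_i\rangle=\operatorname{ord}_{x_i}b_j$, and we put
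\[
m=\sum_j\deg\alpha_j(\cL),\qquad N=\sum_i\langle\rho,\lambda_i\rangle,\qquad A=\bigoplus_{o\in\bar I}H^0(C,\omega_o(\cL)).
\]

\begin{defi}\label{ample}
The pole datum is ample if:
\begin{enumerate}
\item[(a)] $\deg\omega_o(\cL)\geq2$ for all $o\in\bar I$;
\item[(b)] $m\geq6$;
\item[(c)] the group $\pi_1(H_{\rm ad})$ is generated by the $\varpi_o^\vee$ for which $\prod_{j\in o}b_j$ has a zero.
\end{enumerate}
\end{defi}

We assume this throughout, so that $\dim A=N$. The \emph{mirror datum} is $\cL'=\cL\times^TT_\theta$, with $b'_o=\prod_{j\in o}b_j$. It has the same base $A$. Both data are ample as soon as each $b'_o$ has at least six zeros, counted with multiplicity.

Let $\cM$ be the reduced stack of pairs $(E,\varphi)$, where $E$ is a $G$-bundle and $\varphi$ is a section of $(E\times_C\cL)\times^{G\times T}V$ such that $b_j(\varphi)=b_j$. The $\chi_o(\varphi)$ define a morphism $h:\cM\to A$.

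We use the following theorem of Schmitt \cite[\S2.8.1]{Sch}; see also \cite{HH} for a treatment by stacks. Let $R=\bigoplus R_j$ be a representation of a semisimple group, and let $L_j$ be line bundles. Consider the pairs $(E,\varphi)$ with $\varphi\in\bigoplus H^0(E(R_j)\otimes L_j)$. Semistability is a degree inequality. It is imposed on those reductions of $E$ to the parabolic subgroup of a cocharacter $\nu\neq0$ for which $\lim_{t\to0}\nu(t)\varphi$ exists. The semistable pairs form an open substack of finite type with a good moduli space. The map from this space to an affine space, given by multihomogeneous generators of the invariants of $R$, is projective.

We apply this with $R_j=\End(V_{\omega_j})$ and $L_j=\omega_j(\cL)$, and pass to the closed substack $\cM$. We obtain a good moduli space $\cM^{ss}\to M$. By Proposition \ref{quot}, the invariants of $\varphi$ are polynomial functions of $h(E,\varphi)$, so $h:M\to A$ is projective.

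Each geometric point of $M$ is represented by a unique closed point of its fibre, whose automorphism group is reductive \cite{Al}. The locus $M^s$ where this group is finite is open. Its inverse image $\cM^s$ is a Deligne--Mumford stack with coarse space $M^s$.

\subsection{Local structure}
Over $C^\circ$, the section $\varphi$ induces an isomorphism $\theta(E_{\rm ad})\to E_{\rm ad}$ of $\Gad$-bundles. Its relative position at $x_i$ is $t^{-\mu_i}$ for a dominant coweight $\mu_i$. A cocharacter $(\lambda,-\mu)$ of $G_+$, with $\lambda$ and $\mu$ dominant, extends to a map $\bA^1\to V$ exactly when $\mu\leq\lambda$. By the Cartan decomposition, $\varphi$ therefore extends across $x_i$ exactly when $\mu_i\leq\lambda_i$.

Let $\mathcal H$ be the Hecke stack of $\Gad$ bounded by the reduced Schubert varieties $\overline{\Gr}_{\lambda_i}$. Isogenies are \'etale, so $\cM$ is the reduction of a stack which is \'etale over
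\begin{equation}\label{hecke}
\mathcal H\times_{\Bun_{\Gad}\times\Bun_{\Gad},\,(\theta,1)}\Bun_{\Gad}.
\end{equation}
It is stratified by the type $\mu=(\mu_i)$.

Fix $(E,\varphi)$ of type $\mu$, and let $\cE$ be the adjoint bundle. Then $u=\operatorname{Ad}(\varphi)\circ\theta$ is an automorphism of $\cE|_{C^\circ}$ which preserves the Killing form. The stratum of $\mathcal H$ of type $\mu$ is smooth, with tangent complex $R\Gamma(\cE\cap u^{-1}\cE)[1]$. Hence the tangent complex of the corresponding stratum of \eqref{hecke} is $R\Gamma(\cK)$, where
\[
\cK=\big[\cE\cap u^{-1}\cE\xrightarrow{\,1-u\,}\cE\big]
\]
is placed in degrees $-1$ and $0$. We have $H^{-1}(\cK)=\Lie\Aut(E,\varphi)$. The Euler characteristic of $\cK$ is the length of $\cE/(\cE\cap u^{-1}\cE)$, namely $\sum_i\langle2\rho,\mu_i\rangle$.

The next lemma gives the form of Hurtubise and Markman \cite{HM}, with a proof that allows $\theta\neq1$.

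\begin{lem}\label{form}
There are a canonical duality between $H^{-1}(\cK)$ and $H^1(\cK)$, and a canonical nondegenerate alternating form $\omega$ on $H^0(\cK)$.
\end{lem}
\begin{proof}
The Killing form identifies $\cK^\vee[1]$, up to the sign of the differential, with
\[
\cK^\dagger=\big[\cE\xrightarrow{\,1-u^{-1}\,}\cE+u^{-1}\cE\big].
\]
By Serre duality, $H^k(\cK^\dagger)$ is dual to $H^{-k}(\cK)$.

The morphism $\iota=(1,-u^{-1}):\cK\to\cK^\dagger$ is injective. Its cokernel is the natural isomorphism $\cE/(\cE\cap u^{-1}\cE)\to(\cE+u^{-1}\cE)/u^{-1}\cE$, so $\iota$ is a quasi-isomorphism. The morphism $\kappa=(1+u,-1-u^{-1})$ satisfies $2\iota-\kappa=(1-u,1-u^{-1})$, and the identity of $\cE$ is a homotopy from this difference to zero. So $\kappa$ is also a quasi-isomorphism, and it gives both pairings.

Represent a class in $H^0(\cK)$ by a pair $(\xi,y)$, where $\xi$ is a $(0,1)$-form with values in $\cE\cap u^{-1}\cE$ and $y$ is a smooth section of $\cE$ with $\bar\partial y=(1-u)\xi$. The pairing defined by $\kappa$ is
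\[
\omega\big((\xi_1,y_1),(\xi_2,y_2)\big)=\int_C\big(\langle(1+u)\xi_1,y_2\rangle-\langle(1+u)\xi_2,y_1\rangle\big)\wedge dx,
\]
which is alternating.
\end{proof}

\begin{prop}\label{stable}
The scheme $M^s$ is normal of pure dimension $2N$ and has rational singularities. Its smooth locus carries a nondegenerate algebraic $2$-form $\omega$.
\end{prop}
\begin{proof}
At a point of $\cM^s$ we have $H^{-1}(\cK)=0$, hence $H^1(\cK)=0$. This says that the fibre product \eqref{hecke} is transverse along the stratum of type $\mu$. In the smooth topology, $\mathcal H$ is locally the product of this stratum with the transversal slices to the $\Gr_{\mu_i}$ in the $\overline{\Gr}_{\lambda_i}$. By transversality, \eqref{hecke} is locally smooth over the product of these slices.

The slices are normal with rational singularities \cite{Fa}. They have dimension $\langle2\rho,\lambda_i-\mu_i\rangle$, and their strata have even codimension. So $\cM^s$ is normal of dimension $2N$ with rational singularities, and its stratum of type $\lambda$ is smooth with complement of codimension at least two. Normality and rational singularities pass to finite quotients, hence to $M^s$.

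Lemma \ref{form}, applied in families, gives a nondegenerate $2$-form on the stratum of type $\lambda$. The automorphism groups preserve it, so they contain no pseudo-reflections. Outside a closed subset of codimension at least two, they therefore act trivially on the tangent spaces, and the form descends to $M^s$. It extends to the whole smooth locus, where $\omega^N$ has no zero since it has none in codimension one.
\end{proof}

\subsection{Points with infinite automorphism group}

\begin{prop}\label{codim}
We have $\dim(M\smallsetminus M^s)\leq2N-4$.
\end{prop}
\begin{proof}
Let $Y$ be an irreducible component of $M\smallsetminus M^s$. Consider the closed point above its geometric generic point, and a maximal torus $Q$ of its automorphism group. Put $k=\dim Q\geq1$. By spreading out, we obtain a variety $Y_1$, \'etale over $Y$, and a family of pairs of constant type $\mu$ over $Y_1$ on which $Q$ acts.

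At a general point of $Y_1$, the Kodaira--Spencer map is injective, and it takes values in $H^0(\cK)^Q$. Since the automorphism group is reductive, $H^{-1}(\cK)^Q=\Lie Q$. By Lemma \ref{form}, $H^1(\cK)^Q$ also has dimension $k$. Taking the Euler characteristic of $\cK^Q$, we get
\[
\dim Y\leq2k+\sum_i\ell_i ,
\]
where $\ell_i$ is the length at $x_i$ of $\big(\cE/(\cE\cap u^{-1}\cE)\big)^Q$.

On the formal disc at $x_i$, we can trivialize $E_{\rm ad}$ and $\theta(E_{\rm ad})$ so that $Q$ acts on both through one constant homomorphism $Q\to T_{\rm ad}$, which has finite kernel. Then $\varphi$ becomes a loop in the centralizer of $Q$. Let $\Phi_Q$ be the root system of this Levi subgroup. It spans a subspace of codimension at least $k$. The Cartan decomposition in the Levi subgroup gives
\[
\ell_i=\tfrac12\sum_{\alpha\in\Phi_Q}|\langle\alpha,\nu\rangle|
\]
for a Weyl conjugate $\nu$ of $\mu_i$. The right side is a convex function of $\nu$, and $\nu$ lies in the convex hull of the Weyl conjugates of $\lambda_i$. After replacing $\Phi_Q$ by a conjugate, we therefore have
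\[
\langle2\rho,\lambda_i\rangle-\ell_i\ \geq\sum_{\alpha>0,\ \alpha\notin\Phi_Q}\langle\alpha,\lambda_i\rangle .
\]

For each $j\in I$, the positive roots which involve $\alpha_j$ span the whole root space, because the Dynkin diagram is connected. At least $k$ of them lie outside $\Phi_Q$. Expanding $\lambda_i$ in fundamental coweights, we see that the last sum is at least $k\sum_j\langle\alpha_j,\lambda_i\rangle$. Summing over $i$ gives
\[
\dim Y\leq2N-k(m-2)\leq2N-4.\qedhere
\]
\end{proof}

\subsection{Extension of the two-form}
Flenner \cite{Fl} proved that $p$-forms extend to a resolution when the singular locus has codimension at least $p+2$. This is a familiar tool for singular symplectic moduli spaces; see for instance \cite{BS}. Our spaces may be singular in codimension two, so we need a variant. It follows from the formalism of Kebekus and Schnell \cite{KS}.

\begin{lem}\label{depth}
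Let $f:\tilde X\to X$ be a projective resolution of a variety of dimension $n$, and $Y\subset X$ a closed subset of codimension at least $p+2$. Every regular $p$-form on $f^{-1}(X\smallsetminus Y)$ extends to $\tilde X$.
\end{lem}
\begin{proof}
Put $\mathcal I^p=\operatorname{gr}^F_{-p}\operatorname{DR}(IC_X)[p-n]$. We use three facts from Saito's theory \cite[\S\S4 and 8]{KS}.
\begin{itemize}
\item The complex $\mathcal I^p$ is a direct summand of $Rf_*\Omega^p_{\tilde X}$, and $\mathcal H^0(\mathcal I^p)=f_*\Omega^p_{\tilde X}$.
\item We have $\mathcal H^q(\mathcal I^p)=0$ for $p+q>n$, since the de Rham complex lies in nonpositive degrees.
\item The Grothendieck dual of $\mathcal I^p$ is $\mathcal I^{n-p}[n]$.
\end{itemize}
Let $y\in Y$ be a schematic point of codimension $c$ in $X$. By local duality, $H^1_y(\mathcal I^p)$ is the Matlis dual of $\mathcal H^{c-1}(\mathcal I^{n-p})_y$. This vanishes because $c-1>p$. As $\mathcal I^p$ lies in nonnegative degrees, $H^1_y(\mathcal H^0(\mathcal I^p))$ injects into $H^1_y(\mathcal I^p)$. The torsion-free sheaf $f_*\Omega^p_{\tilde X}$ thus has depth at least two at every point of $Y$, and its sections extend across $Y$.
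\end{proof}

\begin{thm}\label{canonical}
Let $X$ be the normalization of an irreducible component of $M$ which meets $M^s$. Then $X$ has trivial canonical sheaf and canonical singularities.
\end{thm}
\begin{proof}
By Proposition \ref{stable}, the inverse image $X^s$ of $M^s$ is a connected component of $M^s$. By Proposition \ref{codim}, its complement in $X$ has codimension at least four. So $\omega^N$ trivializes the canonical sheaf of $X$.

Let $f:\tilde X\to X$ be a projective resolution. On a variety with rational singularities, every form on the smooth locus extends to any resolution \cite[Cor.~1.8]{KS}. Hence $\omega$ is regular on $f^{-1}(X^s)$. By Lemma \ref{depth}, it is regular on $\tilde X$. So is $\omega^N$, which means that all discrepancies are nonnegative.
\end{proof}

\rmq We do not claim that $M$ itself is normal outside $M^s$, or that all its components dominate $A$. The proof does not use that $\omega$ is closed.

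\section{The generic fibre}

\subsection{Symmetries of a general fibre}
Over $C^\circ$, the trivializations of $\cL$ in which all $b_j$ equal $1$ form a torsor under $Z(\Gs)$. This group acts on $T_\theta$ by translations which commute with $W$ and preserve the roots. So a point $a\in A$ gives a section over $C^\circ$ of a twisted form of $T_\theta/W$. The divisor $\kD$ and the cover $T_\theta\to T_\theta/W$ are twisted accordingly.

By Definition \ref{ample}(a), the bundles $\omega_o(\cL)$ are generated by their sections. By generic smoothness and Proposition \ref{rs}(1), there is a dense open subset $A^\sharp\subset A$ whose points satisfy two conditions:
\begin{itemize}
\item over $C^\circ$, the section $a$ meets $\kD$ transversally and only in $\kD^\sharp$;
\item for each $i$, we have $(b(x_i),a(x_i))\in\kc^{rs}$, and all the $a_o(x_i)$ are nonzero.
\end{itemize}
We shall shrink $A^\sharp$ without further mention. For $a\in A^\sharp$, let $\pi:\tilde C\to C$ be the smooth completion of the inverse image of $T_\theta$. This $W$-cover is the same for the mirror system. It is unramified at the $x_i$, because the torus $J$ extends there.

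\begin{lem}\label{monodromy}
The curve $\tilde C$ is connected.
\end{lem}
\begin{proof}
Let $\mathcal U\subset C^\circ\times A$ be the set of $(x,a)$ with $a(x)\notin\kD$. Its $W$-cover is connected. Indeed this is already true for fixed $x$, since evaluation at $x$ is a linear surjection and $T_\theta$ is connected. Over $A^\sharp$, the projection from $\mathcal U$ is a topological fibration. So the monodromy group of a fibre is normal in $W$, and it suffices to show that it contains a reflection of each conjugacy class.

Let $\kD_1\subset\kD$ be the divisor defined by one $W$-orbit of roots. If a general $a$ did not meet $\kD_1$, the inverse image of $\kD_1$ in $C^\circ\times A$ would be $C^\circ\times Y$ for a nonempty hypersurface $Y$. Then $Y$ would be stable under translation by the kernel of evaluation at each $x\in C^\circ$. This is impossible, since these kernels span $A$ by Definition \ref{ample}(a).
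\end{proof}

Let $J^1_a=\pi_*(S\times\tilde C)^W$, and let $J^0_a$ be its fibrewise identity component.

\begin{prop}\label{torsor}
For $a\in A^\sharp$, there is a group scheme $J^0_a\subset J_a\subset J^1_a$ such that $h^{-1}(a)\subset\cM$, if nonempty, is a torsor under the stack of $J_a$-torsors. This holds in families over $A^\sharp$. Moreover:
\begin{enumerate}
\item $J_a=J_a^0$ if all roots of $H$ are primitive, and $J_a=J^1_a$ if all coroots of $H$ are primitive;
\item $h^{-1}(a)\subset\cM^s$.
\end{enumerate}
\end{prop}
\begin{proof}
We show that the local liftings of $(b,a)$ to $[V/G]$ form a gerbe on $C$ with commutative band $J_a$. This is clear where $(b,a)$ lies in $\kc^{rs}$.

At a point where $a$ meets $\kD$, we use \S\ref{units} to replace $[V/G]$ by $[\mathfrak l/L]$, with $L$ of semisimple rank one. By transversality, the determinant of the $\mathfrak{sl}_2$-component of any lifting has a simple zero. So this component does not vanish, and the lifting takes values in $\mathfrak l^{reg}$.

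Now $[\mathfrak l^{reg}/L]\to\mathfrak l/\!/L$ is a gerbe banded by the regular centralizer. By \cite{DG} and \cite[Prop.~2.4.7]{Ng}, the resulting group $J_a$ is the open subgroup of $J_a^1$ formed by the sections whose value at the ramification point lies in $\ker\alpha$, where $\alpha$ is a root of $L$. If $\alpha$ is primitive, $\ker\alpha$ is connected. If $\alpha^\vee$ is primitive, $\ker\alpha$ is the whole group of fixed points of $s_\alpha$ in $S$. This proves the first assertion and (1).

By Lemma \ref{monodromy}, the automorphism groups lie in the finite group $S^W$, and the generic fibre of $J_a$ is anisotropic. Suppose that $\lim\nu(t)\varphi$ existed at the generic point of $C$, for some $\nu\neq0$. The limit would have invariant $a$ and would be fixed by $\nu$, which contradicts anisotropy. So there is no reduction to test, and all points of $h^{-1}(a)$ are semistable. As they all have finite automorphism groups, (2) follows.
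\end{proof}

Every component of $M$ which dominates $A$ therefore meets $M^s$. Together with Theorem \ref{canonical}, this proves Theorem \ref{B}.

\subsection{Duality}
Let $P_a$ be the identity component of $H^1(C,J_a)$. The following result is due to Gallego \cite{Ga}, and the lattice computation follows Donagi and Pantev \cite{DP}.

\begin{prop}\label{dual}
The $P_a$ form an abelian scheme $P$ over $A^\sharp$, and the abelian scheme $P'$ of the mirror is its dual. If $J_a=J^0_a$, then $\pi_0H^1(C,J_a)$ is the group of coinvariants $\Lambda_W$.
\end{prop}
\begin{proof}
Torsors under $J_a^1$ are particular $W$-equivariant $S$-torsors on $\tilde C$, and $J^1_a/J^0_a$ is a finite skyscraper sheaf. So we may work in the analytic topology.

Let $j:C_1\to C$ be the complement of the branch locus of $\pi$. We also write $\Lambda$ for the local system on $C_1$ defined by $\pi$. Hodge theory on $\tilde C$ identifies $H^1(C,\Lie J_a)=(H^1(\tilde C,\co)\otimes\Lambda)^W$ with
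\[
\mathbb V=(H^1(\tilde C,\bR)\otimes\Lambda)^W=\operatorname{im}\big(H^1_c(C_1,\Lambda_\bR)\to H^1(C_1,\Lambda_\bR)\big).
\]

Suppose that $J_a=J_a^0$. The sequence $0\to j_*\Lambda\to\Lie J_a\to J_a^0\to0$ is exact, and $H^1_c(C_1,\Lambda)$ surjects onto $H^1(C,j_*\Lambda)$. Hence
\[
P_a=\mathbb V/\operatorname{im}H^1_c(C_1,\Lambda),\qquad\pi_0H^1(C,J_a)=H^2(C,j_*\Lambda)=\Lambda_W .
\]

Suppose that $J_a=J^1_a$. The group $H^1(C,J^1_a)$ injects into the group of equivariant $S$-torsors on $\tilde C$. By the equivariant exponential sequence, $P_a$ is the quotient of $\mathbb V$ by the image of $H^1_W(\tilde C,\Lambda)$. This last group consists of the classes $c\in H^1(C_1,\Lambda)$ such that $c(\gamma^2)=(1+s)c(\gamma)=0$ for each small loop $\gamma$ around a branch point, where $s$ is the monodromy of $\gamma$. The condition says that $c(\gamma)$ vanishes in $\Lambda_\bR/(1-s)\Lambda_\bR$. Hence
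\[
P_a=\mathbb V/\big(\mathbb V\cap\operatorname{im}H^1(C_1,\Lambda)\big).
\]

The only almost simple groups with a nonprimitive root are the $Sp_{2l}$, $l\geq1$, whose coroots are primitive. So one of the two cases always applies, and $P_a$ is an abelian variety.

For a mirror pair, $H'=H^\vee$. After exchanging the two sides if necessary, we may thus assume that $J_a=J^0_a$ and $J'_a=J'^{\,1}_a$. Poincar\'e duality between $H^1_c(C_1,\Lambda)$ and $H^1(C_1,\Lambda')$ is perfect modulo torsion. It identifies the subspace $\mathbb V'$ with the dual of the quotient $\mathbb V$. The two lattices above are therefore dual to each other.

The pairing is a multiple of the cup product on $\tilde C$. So it is compatible with the Hodge structures and locally constant in $a$. By \cite[4.4.3]{De}, it comes from an isomorphism of abelian schemes $P'\simeq P^\vee$.
\end{proof}

\subsection{Rational points}
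Put $K=\bC(A)$, and let $a$ now denote the generic point of $A$.

\begin{prop}\label{points}
Every connected component of the geometric generic fibre of $M\to A$ contains a $K$-point. Every degree $d\in\pi_1(G)$ occurs.
\end{prop}
\begin{proof}
Assume first that $G=\bar G$. Then $H$ is adjoint, $J_a=J_a^0$, and $\Lambda_W=\pi_1(H_{\rm ad})=\pi_1(\bar G)$. Let $E_0$ be the $\bar G$-bundle on $C$ induced from $\cL$ by $z\mapsto\tau(z)^{-1}$. By Proposition \ref{section}, $(E_0,\sigma(b,a))$ is a $K$-point of the fibre.

Suppose that $b_j(x_i)=0$ with $j\in o$. Then $(b(x_i),a(x_i))\in D_j$. By Proposition \ref{rs}(2), the fibre of $J_a$ at $x_i$ has a cocharacter $\nu$ which is defined over $K$ and conjugate to $\varpi_o^\vee$. It extends to the formal disc. If $t$ is a uniformizer, $\nu(t)$ defines a $J_a$-torsor over $C_K$ which is trivial outside $x_i$.

Twisting by this torsor or by its inverse shifts the component by $\pm\varpi_o^\vee\in\Lambda_W$, and shifts the degree of the bundle in the same way. By Definition \ref{ample}(c), we reach every component and every degree. The $K$-points $(E,\varphi)$ so obtained satisfy $E\simeq E_0$ over $C^\circ_K$.

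For general $G$, put $Z_1=Z/Z_0$. A pair for $G$ is a pair for $\bar G$ together with a lifting of the bundle to $G$. In particular every degree in $\pi_1(G)$ occurs. The abelian varieties of the two groups are isogenous, so each geometric component for $G$ maps onto a component for $\bar G$. It therefore contains a lifting over $\bar K$ of one of the points $(E,\varphi)$ above. It remains to see that all such liftings are defined over $K$.

The obstruction to lifting $E$ lies in $H^2(C_K,Z_1)$. It differs from that of $E_0$ by a class supported at the $x_i$. By purity, such classes come from $H^2(C,Z_1)$, and so does the obstruction of $E_0$. Since $H^2(C,Z_1)=H^2(C_{\bar K},Z_1)$, the obstruction vanishes as soon as it vanishes over $\bar K$. So one lifting is defined over $K$. The others differ from it by elements of $H^1(C_{\bar K},Z_1)=H^1(C,Z_1)$, and are defined over $K$ as well.
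\end{proof}

By Propositions \ref{torsor} and \ref{points}, the generic fibre of a Hitchin variety is a $P_K$-torsor with a rational point. With Proposition \ref{dual}, this proves Theorem \ref{C}.

\section{Proof of the main theorem}

\subsection{Stringy $E$-functions and volume forms}
Let $X$ and $X'$ be as in Theorem \ref{A}. By Theorem \ref{C}, we may identify their restrictions to $A^\sharp$ with $P$ and $P^\vee$. By Theorem \ref{B}, their canonical sheaves have generators $\Omega$ and $\Omega'$.

Choose a projective log resolution $\tilde X\to X$ which is an isomorphism over $P$, and let $\tilde h:\tilde X\to A$ be the induced map. The divisor of $\Omega$ on $\tilde X$ is $\sum k_iF_i$, where $k_i\geq0$ and the $F_i$ have simple normal crossings. For a set $\Sigma$ of indices, let $F_\Sigma^\circ$ be the set of points which lie on $F_i$ exactly when $i\in\Sigma$. For $B\subset A$ constructible, put
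\begin{equation}\label{Est}
\Est(X,B)=\sum_\Sigma E\big(F^\circ_\Sigma\cap\tilde h^{-1}B;u,v\big)\prod_{i\in\Sigma}\frac{uv-1}{(uv)^{k_i+1}-1},
\end{equation}
where $E$ is the Hodge--Deligne polynomial with compact supports. For $B=A$, this is Batyrev's $\Est(X)$ \cite{Ba1}. We use the same notation for $X'$. By additivity, we may assume that $B$ is locally closed.

Fix a polarization $\phi:P\to P^\vee$.

\begin{lem}\label{constant}
We have $\phi^*\Omega'=c\,\Omega$ for a constant $c\in\bC^*$.
\end{lem}
\begin{proof}
Since $\tilde X'$ is proper over $A$, the rational map $\phi:\tilde X\dashrightarrow\tilde X'$ is defined in codimension one. As $\Omega'$ is regular on $\tilde X'$, its inverse image is regular on $\tilde X$. So $\phi^*\Omega'=c\,\Omega$ for a regular function $c$ on $X$. We have $h_*\co_X=\co_A$, because $h$ is proper with geometrically integral generic fibre and $A$ is normal. Thus $c\in\bC[A]$.

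Choose an isogeny $\phi_1:P^\vee\to P$ such that $\phi_1\phi$ is multiplication by an integer $n\geq1$. In the same way, $\phi_1^*\Omega=c_1\Omega'$ with $c_1\in\bC[A]$. Then $cc_1=n^N$, so $c$ is a unit of a polynomial ring.
\end{proof}

\subsection{Volumes of dual abelian varieties}
The following computation is the arithmetic input of \cite{GWZ}.

\begin{lem}\label{tate}
Let $F$ be a nonarchimedean local field and $Y$ an abelian variety over $F$. Let $\phi:Y\to Y^\vee$ be a polarization of degree prime to the residue characteristic, and $\eta$ an invariant form of top degree on $Y^\vee$. Then
\[
\int_{Y(F)}|\phi^*\eta|=\int_{Y^\vee(F)}|\eta| .
\]
\end{lem}
\begin{proof}
Write $\phi_F$ for the map on $F$-points. The ratio of the two sides is $|\ker\phi_F|/|\coker\phi_F|$. We have the exact sequence
\[
0\to\coker\phi_F\to H^1(F,\ker\phi)\to H^1(F,Y)[\phi]\to0 .
\]
We now use the local duality theorems \cite[I.2, I.3]{Mi} and the equality $\phi^\vee=\phi$. The last term is dual to $\coker\phi_F$, and $H^2(F,\ker\phi)$ is dual to $\ker\phi_F$. The local Euler characteristic of $\ker\phi$ is trivial. Hence
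\[
|\coker\phi_F|^2=|H^1(F,\ker\phi)|=|\ker\phi_F|^2.\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{A}}
We spread all the data out over a finitely generated subring $R\subset\bC$ in which $c$ and $\deg\phi$ are invertible. We may assume that $\tilde X$ and $\tilde X'$ are projective over $A_R$, and smooth over $R$ with geometrically irreducible fibres. We may also assume that $A^\sharp$ is dense in every fibre, and that the divisors of $\Omega$ and $\Omega'$ have relative simple normal crossings with unchanged multiplicities.

Fix a homomorphism $R\to\mathbb F_q$, and put $\co=\mathbb F_q[[t]]$ and $F=\mathbb F_q((t))$. Let $\mathbf B\subset A(\co)$ be the set of points whose reduction lies in $B$. Integrating over each residue disc of $\tilde X(\co)$ gives
\begin{equation}\label{count}
\int_{\tilde X(\co)\cap\tilde h^{-1}\mathbf B}|\Omega|=q^{-2N}\sum_\Sigma\#\big(F_\Sigma^\circ\cap\tilde h^{-1}B\big)(\mathbb F_q)\prod_{i\in\Sigma}\frac{q-1}{q^{k_i+1}-1}.
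\end{equation}

By properness, every $F$-point of $\tilde X$ above $\mathbf B$ is integral. The points which do not lie above $A^\sharp(F)$ form a set of measure zero. Write $\Omega=\eta\wedge da$ and $\Omega'=\eta'\wedge da$, where $da$ is a linear volume form on $A$. The relative forms $\eta$ and $\eta'$ are invariant, since the fibres are abelian varieties. By Fubini's theorem, the left side of \eqref{count} equals
\[
\int_{\mathbf B\cap A^\sharp(F)}\Big(\int_{P_a(F)}|\eta_a|\Big)\,|da| .
\]
The same holds for $X'$, with $P_a^\vee$ and $\eta'_a$. By Lemma \ref{constant}, $|\phi^*\eta'_a|=|\eta_a|$. By Lemma \ref{tate}, the inner integrals for $X$ and $X'$ agree. So the right sides of \eqref{count} agree for every homomorphism $R\to\mathbb F_q$.

Clear the denominators and move the negative terms to the other side. We obtain two separated $R$-schemes of finite type, each a disjoint union of products of strata with affine spaces, which have the same number of points for every $R\to\mathbb F_q$. By a theorem of Katz \cite[Thm.~6.1.2]{Ka}, their complex fibres have the same Hodge--Deligne polynomial. In view of \eqref{Est}, this says that
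\[
\Est(X,B)=\Est(X',B),
\]
and Theorem \ref{A} is proved. \qed

\subsection{The smooth case}
Take $G=SL_n$ and $\theta=1$, with an ample datum for which each $\lambda_i$ is a fundamental coweight $\omega^\vee_{j_i}$ and $j_1=1$. We say that the poles are \emph{in general position} if none of the divisors
\[
\sum_i\big(ne_i-k(n-j_i)\big)x_i,\qquad0<k<n,\quad0\leq e_i\leq n,
\]
is principal. The coefficient of $x_1$ is never zero. So once the other poles are fixed, this excludes only finitely many positions of $x_1$. The group $\Gamma=\operatorname{Pic}^0(C)[n]$ acts on $M$ by tensor product.

\begin{cor}\label{smooth}
For poles in general position, there is a single Hitchin variety $X$ for $SL_n$. It is smooth, and
\[
E(X;u,v)=\sum_{\gamma\in\Gamma}\ \sum_{Y\in\pi_0(X^\gamma/\Gamma)}E(Y;u,v)\,(uv)^{N-\frac12\dim Y}.
\]
\end{cor}
\begin{proof}
Put $L=\omega_1(\cL)$. A pair is determined by a vector bundle $E$ of rank $n$ with trivialized determinant and the map $\varphi_1:E\to E\otimes L$. The determinant of $\varphi_1$ has divisor $\sum(n-j_i)x_i$. A nontrivial torus of automorphisms would split off an invariant summand of some rank $0<k<n$. Taking the determinant of $\varphi_1$ on this summand would give $L^k\simeq\co(\sum e_ix_i)$, contrary to general position. So $M=M^s$.

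As the automorphism group of a semistable pair is finite, its algebra of endomorphisms is $\bC$, and the automorphism group is the centre of $SL_n$. The $\lambda_i$ are minuscule, so there is only one stratum. The proof of Proposition \ref{stable} now shows that $M$ is smooth.

The generic fibre is a torsor under the Prym variety of the spectral cover. This cover is ramified with monodromy $\mathfrak S_n$, by Lemma \ref{monodromy} and its proof, so it factors through no nontrivial \'etale cover. Hence the Prym variety is connected and contains $\Gamma$. So $X$ is unique, $\Gamma$ acts faithfully on it, and $X/\Gamma$ is a Hitchin variety for $PGL_n$.

Theorem \ref{A} gives $E(X)=\Est(X/\Gamma)$. The group $\Gamma$ preserves $\omega$. So it contains no pseudo-reflections, and the age of a fixed component is half its codimension. By Batyrev's theorem \cite{Ba2}, $\Est(X/\Gamma)$ is then the orbifold $E$-polynomial, which is the sum in the statement.
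\end{proof}

\rmq The proof exhibits these particular spaces inside a moduli space of $L$-twisted Higgs bundles, so Corollary \ref{smooth} is the case closest to \cite{GWZ,MS}. Our proof of Theorem \ref{B} uses the triviality of the canonical bundle of $C$, and we make no claim for curves of other genera.

\end{document}
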